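\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[teo]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\Ein}{E_{\mathrm{in}}}
\newcommand{\Eout}{E_{\mathrm{out}}}
\newcommand{\Ebd}{E_{\partial}}
\renewcommand{\d}{{\rm d}}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\infl}{Inf}
\DeclareMathOperator{\two}{Two}

\title[Slab percolation for the disordered Ising model]{Slab percolation for the Ising model \\ with random couplings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Ising model on $\Z^d$, $d\geq3$, with independent ferromagnetic couplings of arbitrary common law. We prove that its averaged random-cluster measure percolates in thick slabs at every temperature below the critical one. This settles the Ising case of a conjecture of Wouts, and makes his coarse graining valid in the whole supercritical phase of the dilute Ising model. As in the work of Alves and Baldasso on majority dynamics, we obtain a sharp threshold by bounding the influences of the environment by those that appear in the derivative with respect to the parameter. The other main ingredient is a gluing inequality for the averaged measure, which substitutes for the domain Markov property that this measure lacks.
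\end{abstract}

\maketitle

\section{Introduction}

Most of what is known about the supercritical phase of percolation models in three or more dimensions comes from renormalisation, and renormalisation starts from percolation in a slab. Grimmett and Marstrand~\cite{gm} proved that slab percolation holds down to the critical point for independent percolation, and Bodineau~\cite{bod} did so for the Ising model. In this paper we prove it for the Ising model with quenched random couplings.

Let $d \geq 3$ and attach to the edges of $\Z^d$ independent couplings $J_e\in[0,\infty)$ with common law $\nu$. We write $\P$ and $\E$ for probability and expectation with respect to $J$. When $\nu$ is a Bernoulli law, one speaks of the dilute Ising model. The random-cluster measure of the Ising model on a finite graph $G=(V,E)$, at inverse temperature $\beta$, is
\begin{equation}
\phi^{\xi}_{G,\beta}[\omega]\;\propto\;2^{k^\xi(\omega)}\prod_{e\in E}\big(e^{2\beta J_e}-1\big)^{\omega_e},\qquad \omega\in\{0,1\}^E.
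\end{equation}
Here the boundary condition $\xi$ identifies some vertices, and $k^\xi(\omega)$ counts the open clusters after these identifications. We write $\xi=0$ when nothing is identified, and $\xi=1$ when $G$ is a box whose boundary is identified to a point. The \emph{averaged measure} is
\begin{equation}
\P_{G,\beta}[\,\cdot\,]=\E\,\phi^0_{G,\beta}[\,\cdot\,].
\end{equation}
With $B_n=[-n,n]^d\cap\Z^d$, the averaged spontaneous magnetisation and the critical point are
\begin{equation}
M(\beta)=\inf_{n\geq1}\E\,\phi^1_{B_n,\beta}[0\lr\partial B_n],\qquad \beta_c=\inf\{\beta: M(\beta)>0\}.
\end{equation}
It is known that $\beta_c<\infty$ when $\P[J_e>0]$ exceeds the threshold $p_c$ of bond percolation on $\Z^d$~\cite{accn}.

Wouts~\cite{w1} developed the renormalisation theory of this model under the hypothesis that the averaged measure percolates in slabs. He conjectured, for random-cluster measures of any cluster weight $q \geq 1$, that the threshold for this hypothesis is the critical point. Our main result proves the conjecture for the Ising model, $q=2$. Let
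\[
S(n,H)=\{0,\dots,n\}^2\times\{0,\dots,H\}^{d-2}.
\]

\begin{teo}\label{t:slab}
Let $d\geq3$ and let $\nu$ be any probability measure on $[0,\infty)$. For every $\beta>\beta_c$, there exist $H\in\N$ and $c>0$ such that
\begin{equation}\label{eq:slab}
\P_{S(n,H),\beta}[x\lr y]\geq c,
\end{equation}
for all $n\geq1$ and all $x,y\in S(n,H)$.
\end{teo}

\begin{remark}
The law $\nu$ may have an atom at zero and need not have any moment. Since~\eqref{eq:slab} implies $M(\beta)>0$, the threshold for slab percolation is exactly $\beta_c$.
\end{remark}

Together with~\cite{w1}, Theorem~\ref{t:slab} describes the geometry of the whole supercritical phase. Let $\Lambda_N$ be the graph formed by the edges with at least one endpoint in $\{1,\dots,N-1\}^d$, and say that a cluster is \emph{crossing} if it touches all $2d$ faces of $\Lambda_N$.

\begin{teo}\label{t:coarse}
Let $d\geq3$, let $\nu$ have bounded support, and let $\beta>\beta_c$. There exist $c,C>0$ such that, for $N$ large and $C\log N\leq \ell\leq N$,
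\begin{equation}
\E\inf_{\xi}\phi^\xi_{\Lambda_N,\beta}\left[\begin{array}{c}\text{there is a crossing cluster, and no other}\\ \text{cluster has diameter at least }\ell\end{array}\right]\geq1-e^{-c\ell},
\end{equation}
where $\xi$ ranges over the boundary conditions induced by configurations outside $\Lambda_N$.
\end{teo}

\begin{remark}
Slab percolation is also a hypothesis in the work on the Wulff construction~\cite{w2}, on slow Glauber dynamics~\cite{w3} and on metastability~\cite{bgw} for the dilute Ising model. For $d\geq3$ it can now be replaced there by $\beta>\beta_c$. The other hypotheses of those papers are not affected.
\end{remark}

\bigskip

\noindent\textbf{Overview of the proofs.} The averaged measure has no domain Markov property~\cite{w1}. Learning that a cluster is finite biases the couplings around it downwards, at all distances, so the exploration of~\cite{gm} cannot be restarted. The quenched measure does have this property, but it is not translation invariant, and Bodineau's proof uses translation invariance through the positivity of the surface tension~\cite{lp}.

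Alves and Baldasso~\cite{ab} face a similar situation in majority dynamics, where Poisson clocks play the role of our couplings. They regard a crossing as a Boolean function of two families of variables, of which Russo's formula sees only one. They bound the influences of the other family by those of the first, and they prove quenched arm estimates outside a polynomially small set of environments. We follow this plan. Comparing the influence of a coupling with that of the corresponding edge gives a sharp threshold inequality for the averaged measure (Proposition~\ref{p:influence}). It also turns averaged lower bounds into quenched ones (Lemma~\ref{l:quenched}), from which we deduce a two-arm estimate. The natural explorations have large revealment above the critical point, so we use the influence inequality of~\cite{bkkkl,tal} where~\cite{ab} uses the OSSS inequality.

To apply a sharp threshold result we need connections to start from. They come from the gluing inequality
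\begin{equation}\label{eq:glue_intro}
\P_{G,\beta+\delta}[v\lr S]\geq c\,\delta\;\P_{G,\beta}[v\lr Y]\,\min_{y\in Y}\P_{G,\beta}[y\lr S],
\end{equation}
whose constant does not depend on the size of the intermediate set $Y$. To prove it, we condition on the cluster of $S$ and expand the two-point function outside the cluster as a sum over trails. The joint weight of a trail and the cluster is bounded below by a product of two factors, both decreasing in the couplings that belong to neither. The Harris inequality then removes the bias.

Iterating~\eqref{eq:glue_intro} steers a path towards a prescribed point at a constant cost per dyadic scale. The sharp threshold improves this to a constant cost per factor $\lambda$ in scale, with $\lambda$ as large as we wish. The total cost is then a small power of the distance, and a second use of the sharp threshold removes it. We conclude by static renormalisation.

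\bigskip

\noindent\textbf{Related works.} For constant couplings, the coarse graining is due to Pisztora~\cite{pis}, and Severo~\cite{sev} gave a short proof of Bodineau's theorem. Supercritical sharpness was recently established for real-valued spin models~\cite{gkpps} and for double random currents~\cite{gpps}. For random couplings, to our knowledge, slab percolation was available only where it follows from a comparison with a model without disorder~\cite{accn}, for instance when $\E\tanh(\beta J_e)>p_c$; see~\cite{w1}. Such comparisons do not in general reach $\beta_c$.

Several of our tools come from elsewhere. The shape of~\eqref{eq:glue_intro} is that of an inequality proposed by Kozma and Nitzan~\cite{kn} for independent percolation, where no change of parameter is allowed. Its proof uses the conditioning of Duminil-Copin and Tassion~\cite{dct} and the backbone expansion of~\cite{aiz,af}. The two-arm estimate adapts an argument of Cerf~\cite{cerf}. Two-arm estimates and sharp thresholds were combined for independent percolation in~\cite{dkt,cmt,eh}, and our Sections~\ref{s:threshold} and~\ref{s:slab} are in the spirit of these papers.

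\bigskip

\noindent\textbf{Open problems.} The expansion into trails is specific to the Ising model, and we do not treat the conjecture of Wouts for other values of $q$. We also use that the couplings of different edges are independent, so site dilution is not covered. Finally, our argument increases $\beta$ several times and says nothing about the value of $M(\beta_c)$.

\bigskip

\noindent\textbf{Organization of the paper.} Section~\ref{s:basic} collects standard facts and reduces the problem to couplings with finitely many positive values. Section~\ref{s:glue} proves the gluing inequality. Section~\ref{s:influence} deals with influences, which we use in Section~\ref{s:threshold} to obtain a sharp threshold for connection events. Theorem~\ref{t:slab} is proved in Section~\ref{s:slab}, up to the two-arm estimate, whose proof is in Section~\ref{s:two}. Section~\ref{s:coarse} deduces Theorem~\ref{t:coarse}.

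\section{Basic properties}\label{s:basic}

Distances are measured in the supremum norm, $B(x,r)=x+B_r$, and $\partial B(x,r)$ is the set of points at distance exactly $r$ from $x$. Subsets of $\Z^d$ are identified with the subgraphs they induce. The event $\{S\lr S'\}$ asks for an open path, possibly of length zero, that does not use the identifications of the boundary condition.

We use the following facts freely; see~\cite{grim}. The measures $\phi^\xi_{G,\beta}$ satisfy the FKG inequality, and they are stochastically increasing in each $\beta J_e$ and in $\xi$. Given the states of some edges, the remaining ones follow a measure of the same kind, with the induced boundary condition. Hence, for $A$ increasing, $\P_{G,\beta}[A]$ is non-decreasing in $G$ and in $\beta$. By the Harris inequality for $J$, the measure $\P_{G,\beta}$ also satisfies the FKG inequality.

Let $\phi=\phi^\xi_{G,\beta}$ and $t_e=\tanh(\beta J_e)$. Given all other edges, the odds that $e$ is open are $e^{2\beta J_e}-1$ if its endpoints are connected without $e$ (identifications allowed), and half of this otherwise. Let $b_e$ be the probability of such a connection given $\omega_e=0$. Summing over the other edges gives
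\begin{equation}\label{eq:psi}
\phi[\omega_e=1]=\psi_{b_e}(t_e),\qquad\text{where }\psi_b(t)=\frac{(1+b)t}{1+bt}.
\end{equation}
Note that $\frac12\leq\psi_b'\leq2$ on $[0,1]$, for every $b\in[0,1]$. For an increasing event $A$, set $\nabla_e A=\phi[A|\omega_e=1]-\phi[A|\omega_e=0]\geq0$. Then
\begin{equation}\label{eq:one_edge}
\phi[A]=\phi[A|\omega_e=0]+\psi_{b_e}(t_e)\nabla_eA.
\end{equation}
The conditional measures are those obtained by deleting and by contracting $e$. Thus $\phi[A|\omega_e=0]$, $b_e$ and $\nabla_eA$ do not depend on $J_e$.

The next lemma is an instance of the comparison method of~\cite{accn}.

\begin{lemma}\label{l:reduction}
It suffices to prove Theorem~\ref{t:slab} when $\nu$ is supported on a finite subset of $(0,\infty)$.
\end{lemma}

\begin{proof}
Suppose that two laws of $t_e$ are such that $\E\psi_b(t_e)$ is larger for the second, for every $b\in[0,1]$. Replacing one edge at a time and using~\eqref{eq:one_edge}, we see that $\E\phi[A]$ is larger for the second law, for every increasing $A$ and every boundary condition.

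Let $\beta>\beta_c$, so that $\P[J_e>0]>0$, and take $\beta_c<\beta'<\beta''<\beta'''<\beta$. Set $J_e^{(n)}=\min\{n,(\lfloor nJ_e\rfloor+1)/n\}$. By the bounds on $\psi'_b$, for each $a>0$,
\[
\E\psi_b(\tanh aJ_e^{(n)})\longrightarrow\E\psi_b(\tanh aJ_e)\quad\text{uniformly in }b,
\]
and the limit is strictly increasing in $a$, with increments bounded below uniformly in $b$. So, for $n$ large, the model $(J^{(n)},\beta'')$ dominates $(J,\beta')$, and $(J,\beta)$ dominates $(J^{(n)},\beta''')$. The first comparison shows that $\beta'''$ is above the critical point of $J^{(n)}$. The second transfers~\eqref{eq:slab} from $(J^{(n)},\beta''')$ to $(J,\beta)$.
\end{proof}

Until the end of Section~\ref{s:two} we assume that $\nu$ is supported on a finite subset of $(0,\infty)$. We fix $\beta_0>\beta_c$ and $\varepsilon\in(0,1/7)$, and set
\[
\beta_i=\beta_0+i\varepsilon,\qquad 0\leq i\leq 7.
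\]
It is enough to prove~\eqref{eq:slab} at $\beta_7$. All inverse temperatures lie in $[\beta_0,\beta_7]$. Constants $c,C>0$ may change from line to line and depend only on $d$, $\nu$, $\beta_0$ and $\varepsilon$. In particular, $c\leq t_e\leq1-c$, and each edge is open with probability in $[c,1-c]$ given the others.

Write each edge as $e=\{x_e,x_e+\mathbf{e}_i\}$, with $\mathbf e_i$ a basis vector, and define, for $r\geq2$,
\begin{equation}
\Delta_e(r)=\phi^1_{B(x_e,r),\beta}[\omega_e=1]-\phi^0_{B(x_e,r),\beta}[\omega_e=1],\qquad \bar\Delta_\beta(r)=\E\Delta_e(r).
\end{equation}
By symmetry, $\bar\Delta_\beta(r)$ does not depend on $e$.

\begin{lemma}\label{l:delta}
For all $r\geq2$, we have $\int_{\beta_0}^{\beta_7}\bar\Delta_\beta(r)\,\d\beta\leq C/r$.
\end{lemma}

\begin{proof}
Let $\Lambda=B_{\lfloor r/2\rfloor}$. The logarithm of the ratio between the wired and free partition functions of $\Lambda$ lies in $[-|\partial\Lambda|\log2,0]$. Its derivative in $\beta$ is
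\[
\sum_{e\subset\Lambda}\frac{2J_e}{1-e^{-2\beta J_e}}\Big(\phi^1_{\Lambda,\beta}[\omega_e=1]-\phi^0_{\Lambda,\beta}[\omega_e=1]\Big)\geq c\sum_{e\subset\Lambda}\Delta_e(r),
\]
because $\Lambda\subset B(x_e,r)$ for each of its edges. Integrate in $\beta$ and take expectations.
\end{proof}

\bigskip

\noindent\textbf{The influence inequality.} Let $f:[0,1]^n\to\{0,1\}$ be measurable and non-decreasing, with mean $p$ under Lebesgue measure. Let $\infl_i(f)$ be the probability that $f$ takes different values when its $i$-th coordinate is set to $0$ and to $1$. There is a universal $c>0$ such that, if $\infl_i(f)\leq\rho$ for all $i$, then
\begin{equation}\label{eq:bkkkl}
\sum_{i=1}^n\infl_i(f)\geq c\,p(1-p)\log\frac{1}{2\rho}.
\end{equation}
See~\cite{bkkkl,tal}, and~\cite[Chapter~4]{pog} for this formulation.

\section{The gluing inequality}\label{s:glue}

In this section, $G=(V,E)$ is a finite subgraph of $\Z^d$. We first realise an increase of $\beta$ by independent sprinkling. Give each edge an independent exponential clock of rate one, and let $\zeta^s$ be the set of edges whose clock has rung by time $s$. Given $J$, sample $\omega$ from $\phi^0_{G,\beta}$, independently of the clocks, and put $\omega^s=\omega\cup\zeta^s$.

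\begin{lemma}\label{l:sprinkle}
There exists $c>0$ such that, for every $J$, the law of $\omega^{c\delta}$ is stochastically dominated by $\phi^0_{G,\beta+\delta}$.
\end{lemma}

\begin{proof}
We sample $\omega$, $\zeta^s$ and $\omega'\sim\phi^0_{G,\beta+\delta}$ one edge at a time. Suppose that $\omega'\geq\omega$ on the edges sampled so far. By~\eqref{eq:psi}, raising the inverse temperature by $\delta$ on the next edge alone increases its conditional probability of being open by at least $c\delta$. Raising it on the other edges, and replacing the past of $\omega$ by that of $\omega'$, can only increase this probability further. Since $\zeta^s$ contains the edge with probability at most $s$, we can keep $\omega'\geq\omega^s$ when $s=c\delta$.
\end{proof}

Next we recall the high-temperature expansion. For $F\subset E$, let $Z(F)$ be the sum of $t^\eta=\prod_{e\in\eta}t_e$ over the sets $\eta\subset F$ in which every vertex has even degree. Then $\phi^0_{G,\beta}[x\lr y]Z(E)$ is the sum of $t^\eta$ over the sets $\eta\subset E$ whose set of odd vertices is $\{x\}\triangle\{y\}$. Moreover, the normalising constant of $\phi^0_{G,\beta}$ is $2^{|V|}Z(E)\prod_e(1-t_e)^{-1}$, so that
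\begin{equation}\label{eq:closed}
\phi^0_{G,\beta}[F\text{ is closed}]=R_F\prod_{e\in F}(1-t_e),\qquad\text{where } R_F=\frac{Z(E\setminus F)}{Z(E)}.
\end{equation}
The ratio $R_F$ is \emph{non-increasing in every} $t_e\in[0,1)$. For $e\in F$, this is because $Z(E)$ is non-decreasing. For $e\notin F$, it is because the event in~\eqref{eq:closed} is decreasing.

Fix a non-empty set $W\subset V$ and a vertex $v\notin W$. Split $E$ into $\Ein$, $\Ebd$ and $\Eout$, the edges with two, one and no endpoints in $W$. Let $G/W$ be the multigraph with edge set $\Ebd\cup\Eout$ obtained by contracting $W$ to a point. We write $Z^W$ and $R^W_F$ for the quantities above in $G/W$. By~\eqref{eq:closed} and monotonicity in the boundary condition,
\begin{equation}\label{eq:RW}
R^W_F\leq R_F,\qquad\text{for } F\subset\Ebd\cup\Eout.
\end{equation}
We want to compare
\begin{equation}
\Theta(W)=\phi^0_{G/W,\beta}[v\lr W]\quad\text{and}\quad \Sigma(W)=\sum_{\substack{xy\in\Ebd\\ x\notin W}}\phi^0_{G\setminus W,\beta}[v\lr x].
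\end{equation}
The first part of the next lemma is a form of the Simon--Lieb inequality~\cite{simon,lieb}. The second part says that this inequality survives on average, even after the couplings are biased by the event that $\Ebd$ is closed.

\begin{lemma}\label{l:trails}
For every $J$, we have $\Theta(W)\leq\Sigma(W)$. Furthermore, if $a\geq0$ is a function of $(J_e)_{e\in\Ein}$ and $Q=\phi^0_{G,\beta}[\Ebd\text{ is closed}]$, then
\begin{equation}\label{eq:biased}
\E[a\,Q\,\Sigma(W)]\geq c\;\E[a\,Q]\;\E[\Theta(W)].
\end{equation}
\end{lemma}

\begin{proof}
Order the edges. Call $\eta\subset\Ebd\cup\Eout$ admissible if $v$ is its only odd vertex outside $W$. We explore an admissible $\eta$ starting from $v$. At the current vertex, examine in order the incident edges not yet examined, until one is found in $\eta$, and move along it. By parity, such an edge exists as long as we are outside $W$. Stop on reaching $W$.

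This produces a trail $\gamma$, whose last edge $e_\gamma$ is its only edge in $\Ebd$. The set $\bar\gamma\supset\gamma$ of examined edges is determined by $\gamma$. Let $\Gamma$ be the set of trails that can arise; it does not depend on $J$. The admissible sets that produce $\gamma$ are exactly the unions of $\gamma$ with a subset of $(\Ebd\cup\Eout)\setminus\bar\gamma$ that is even outside $W$. Therefore
\begin{equation}\label{eq:theta_sum}
\Theta(W)=\sum_{\gamma\in\Gamma}X_\gamma,\qquad\text{where }X_\gamma=t^\gamma R^W_{\bar\gamma}.
\end{equation}
Applying the same decomposition to the admissible sets with exactly one edge in $\Ebd$ gives
\begin{equation}\label{eq:sigma_sum}
\Sigma(W)\geq\sum_{\substack{xy\in\Ebd\\x\notin W}}t_{xy}\,\phi^0_{G\setminus W,\beta}[v\lr x]=\sum_{\gamma\in\Gamma}t^\gamma\,\frac{Z(\Eout\setminus\bar\gamma)}{Z(\Eout)}.
\end{equation}
The last ratio is $R^W_{\bar\gamma}$ evaluated with $t=0$ on $\Ebd$, so it is at least $R^W_{\bar\gamma}$. This proves the first claim.

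For the second, note that $Z(\Ein\cup F)=Z(\Ein)Z(F)$ whenever $F\subset\Eout$. Hence, by~\eqref{eq:closed},
\begin{equation}\label{eq:swap}
Q\;t^\gamma\,\frac{Z(\Eout\setminus\bar\gamma)}{Z(\Eout)}
=t^\gamma R_{\bar\gamma}\cdot\frac{Z(E\setminus(\bar\gamma\cup\Ebd))}{Z(E\setminus\bar\gamma)}\prod_{e\in\Ebd}(1-t_e).
\end{equation}
By~\eqref{eq:RW}, $t^\gamma R_{\bar\gamma}\geq X_\gamma$. The fraction on the right is $R_{\Ebd}$ evaluated with $t=0$ on $\bar\gamma$, which is at least $R_{\Ebd}$ evaluated with $t=0$ on $\gamma$ only. Let $Q_\gamma$ be the value of $Q$ when the couplings on $\gamma$ are set to zero. We conclude that~\eqref{eq:swap} is at least $(1-t_{e_\gamma})X_\gamma Q_\gamma$, and thus
\begin{equation}\label{eq:pointwise}
Q\,\Sigma(W)\geq c\sum_{\gamma\in\Gamma}X_\gamma Q_\gamma.
\end{equation}

Now $X_\gamma$ does not depend on the couplings of $\Ein$, and $aQ_\gamma$ does not depend on those of $\gamma$. Both are non-increasing in all the remaining couplings. Condition on the couplings of $\Ein\cup\gamma$ and apply the Harris inequality to the rest. This gives
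\[
\E[aQ_\gamma X_\gamma]\geq\E\Big[\E[aQ_\gamma\,|\,J_{\Ein}]\;\E[X_\gamma\,|\,J_\gamma]\Big]=\E[aQ_\gamma]\,\E[X_\gamma]\geq\E[aQ]\,\E[X_\gamma],
\]
where we used that $\Ein$ and $\gamma$ are disjoint and that $Q_\gamma\geq Q$. Summing over $\gamma$ and using~\eqref{eq:theta_sum} and~\eqref{eq:pointwise} proves~\eqref{eq:biased}.
\end{proof}

Put $h(W)=\E\Theta(W)$ if $v\notin W$, and $h(W)=1$ if $v\in W$. This is a deterministic function, non-decreasing in $W$, and $h(W)\geq\P_{G,\beta}[v\lr W]$.

\begin{prop}[Gluing inequality]\label{p:glue}
Let $v\in V$, let $S\subset V$ be non-empty, and let $\mathcal C$ be the set of vertices connected to $S$. Then
\begin{equation}\label{eq:glue_h}
\P_{G,\beta+\delta}[v\lr S]\geq c\,\delta\sum_W\P_{G,\beta}[\mathcal C=W]\,h(W).
\end{equation}
In particular,~\eqref{eq:glue_intro} holds for every non-empty $Y\subset V$.
\end{prop}

\begin{proof}
Write $\mathbf P$ and $\mathbf E$ for the joint law of $J$, $\omega$ and the clocks. Let $\mathcal C^s$ be the set of vertices connected to $S$ in $\omega^s$, and let $u(s)=\mathbf P[v\in\mathcal C^s]$. Closed edges open at rate one, so
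\[
u'(s)=\sum_{W\supset S,\,W\not\ni v}\ \sum_{\substack{xy\in\Ebd\\x\notin W}}\mathbf P[\mathcal C^s=W,\ v\lr x\text{ in }\omega^s].
\]
The event $\{\mathcal C^s=W\}$ says that $\Ebd$ is closed in $\omega$ and in $\zeta^s$, and that every vertex of $W$ is connected to $S$ by edges of $\omega^s\cap\Ein$. Given $J$ and given that $\Ebd$ is closed in $\omega$, the restrictions of $\omega$ to $\Ein$ and $\Eout$ are independent and follow free measures. Hence $\mathbf P[\mathcal C^s=W|J]=aQ$, where $a$ depends on $J$ only through $\Ein$, and the inner sum above is at least $\E[aQ\Sigma(W)]$. By Lemma~\ref{l:trails},
\[
u'(s)\geq c\,\mathbf E\big[h(\mathcal C^s)\mathbf 1_{v\notin\mathcal C^s}\big]=c\big(\mathbf E[h(\mathcal C^s)]-u(s)\big)\geq c\big(\mathbf E[h(\mathcal C^0)]-u(s)\big).
\]
Thus $u(s)\geq(1-e^{-cs})\mathbf E[h(\mathcal C^0)]$, and Lemma~\ref{l:sprinkle} gives~\eqref{eq:glue_h}.

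The sum in~\eqref{eq:glue_h} is at least the probability that $\mathcal C$ meets the cluster of $v$ in an independent sample of $\P_{G,\beta}$. Condition on the latter cluster and, if it meets $Y$, choose a point $y$ of the intersection. This point belongs to $\mathcal C$ with probability $\P_{G,\beta}[y\lr S]$, which gives~\eqref{eq:glue_intro}.
\end{proof}

A fixed increase of $\beta$ is enough to glue any number of connections.

\begin{lemma}\label{l:chain}
Let $Y_0,\dots,Y_n\subset V$ be non-empty and suppose that $\P_{G,\beta}[y\lr Y_{i+1}]\geq p$ for all $i<n$ and $y\in Y_i$. Then $\P_{G,\beta+\varepsilon}[y\lr Y_n]\geq(cp)^{2n}$ for all $y\in Y_0$.
\end{lemma}

\begin{proof}
By repeating $Y_n$, increase the number of steps to $2^K\leq 2n$. Glue the steps in pairs, then the pairs in pairs, and so on, using~\eqref{eq:glue_intro} with $\delta=\varepsilon2^{-k}$ in round $k$. After round $k$, each block of $2^k$ steps has probability at least $p_k$, where $p_0=p$ and $p_k=c\varepsilon2^{-k}p_{k-1}^2$. We may assume $c\varepsilon\leq1$, and then
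\[
p_K^{2^{-K}}=p\prod_{k=1}^K(c\varepsilon2^{-k})^{2^{-k}}\geq\frac{c\varepsilon p}{4}.\qedhere
\]
\end{proof}

\begin{lemma}\label{l:poly}
There exist $\theta,C>0$ such that
\begin{equation}\label{eq:theta}
\P_{B_n,\beta_1}[0\lr\partial B_n]\geq\theta,\qquad\text{for all }n\geq1,
\end{equation}
and, for all $1\leq r\leq R$ and $y\in B_R$,
\begin{equation}\label{eq:poly}
\P_{B_{2R},\beta_2}[y\lr B_r]\geq\Big(\frac{r}{2R}\Big)^{C}.
\end{equation}
\end{lemma}

\begin{proof}
Apply~\eqref{eq:glue_h} at $\beta_0$, with $G=B_n$, $v=0$ and $S=\partial B_n$. Since $h(W)\geq h(S)\geq M(\beta_0)$ for $W\supset S$, we obtain~\eqref{eq:theta}.

For~\eqref{eq:poly} we steer as in~\cite{gm}. Let $2\leq\rho\leq R$ and $\ell=\lfloor\rho/2\rfloor$, and set
\[
Y_i=\{z\in B_\rho:|z_j|\leq\lceil\rho/2\rceil\text{ for all }j\leq i\},\qquad 0\leq i\leq d.
\]
For $z\in Y_{i-1}$, let $F$ be the set of $w\in\partial B_\ell$ with $|w_i|=\ell$ and $w_jz_j\leq0$ for all $j$. Then $z+F\subset Y_i$. The set $\partial B_\ell$ is covered by $d2^d$ images of $F$ under lattice symmetries, and $B(z,\ell)\subset B_{2R}$. So~\eqref{eq:theta} gives $\P_{B_{2R},\beta_1}[z\lr Y_i]\geq\theta/(d2^d)$. These $d$ steps lead from $B_\rho$ to $B_{\lceil\rho/2\rceil}$. At most $d\lceil\log_2(R/r)\rceil$ steps therefore lead from $B_R$ into $B_r$, and Lemma~\ref{l:chain} concludes the proof.
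\end{proof}

\section{Influence of the couplings}\label{s:influence}

Under the averaged measure, an increasing event is a monotone function of two independent families of variables. One generates the couplings and the other generates the edges. In the manner of~\cite{ab}, we bound the influences of both families by the terms of the derivative in $\beta$. In this section, $\phi=\phi^0_{G,\beta}$ for a finite subgraph $G$ of $\Z^d$, and $\cov$ is the covariance under $\phi$.

\begin{prop}\label{p:influence}
Let $A$ be increasing and suppose that $\E\cov(\mathbf 1_A,\omega_e)\leq\rho$ for every edge $e$. Then
\begin{equation}
\frac{\d}{\d\beta}\P_{G,\beta}[A]\geq c\,\P_{G,\beta}[A]\big(1-\P_{G,\beta}[A]\big)\log\frac{c}{\rho}.
\end{equation}
\end{prop}

\begin{proof}
Take independent uniform variables $(V_e,U_e)_{e\in E}$ on $[0,1]$, and write $J_e$ as a non-decreasing function of $V_e$ with values in the support of $\nu$. As in~\cite{gg}, sample $\omega$ in a fixed order, declaring $e$ open if $U_e$ exceeds the conditional $\phi$-probability that $e$ is closed given the earlier edges. This probability is non-increasing in $J$ and in the earlier edges. So $f=\mathbf 1_A(\omega)$ is a non-decreasing function of $(V,U)$, with mean $\P_{G,\beta}[A]$.

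The influence of $V_e$ is the mean increase of $\phi[A]$ when $V_e$ goes from $0$ to $1$. By~\eqref{eq:one_edge}, it is at most $\E\nabla_eA$. Writing $\omega_{<e}$ for the earlier edges, the influence of $U_e$ is
\[
\E\,\phi\Big[\phi[A\,|\,\omega_{<e},\omega_e=1]-\phi[A\,|\,\omega_{<e},\omega_e=0]\Big].
\]
This is also at most $\E\nabla_eA$. Indeed, both conditional probabilities are increasing in $\omega_{<e}$, whose law lies stochastically between its laws given $\omega_e=0$ and given $\omega_e=1$.

Finally, $\nabla_eA\leq C\cov(\mathbf 1_A,\omega_e)$, and~\eqref{eq:one_edge} gives $\frac{\d}{\d\beta}\phi[A]\geq c\sum_e\nabla_eA$. The claim follows from~\eqref{eq:bkkkl}.
\end{proof}

For connection events, the covariances are controlled by the quantity in Lemma~\ref{l:delta}.

\begin{lemma}\label{l:cov}
Let $A=\{S\lr S'\}$. Suppose that $B=B(x_e,r)$ is contained in $G$, and that $B$ is either disjoint from $S\cup S'$ or contained in one of the two sets. Then $\cov(\mathbf 1_A,\omega_e)\leq2\Delta_e(r)$.
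\end{lemma}

\begin{proof}
Let $\mu$ be the probability measure proportional to $(1+\mathbf 1_A)\phi$. Fix an edge $g$ of $B$ and the states of all other edges. We claim that the odds that $g$ is open under $\mu$ are at most the corresponding odds under $\phi^1_{B,\beta}$.

If $g$ is not pivotal for $A$, the odds under $\mu$ are those under $\phi$, and the claim is clear. If $g$ is pivotal, then $B$ is disjoint from $S\cup S'$. Without $g$, the endpoints of $g$ are not connected to each other, but both are connected to $\partial B$. The odds under $\mu$ and under $\phi^1_{B,\beta}$ are then both equal to $e^{2\beta J_g}-1$. This proves the claim.

The odds under $\phi^1_{B,\beta}$ are increasing in the configuration. By Holley's theorem~\cite[Theorem~4.8]{ghm}, given the edges outside $B$, the measure $\mu$ is dominated by $\phi^1_{B,\beta}$. Hence
\[
\frac{\cov(\mathbf 1_A,\omega_e)}{1+\phi[A]}=\mu[\omega_e=1]-\phi[\omega_e=1]\leq\Delta_e(r).\qedhere
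\]
\end{proof}

The comparison between couplings and temperature also yields quenched lower bounds. The next lemma is a reverse hypercontractive estimate in the spirit of~\cite{borell}, with an increase of $\beta$ in the role of the noise.

\begin{lemma}\label{l:quenched}
There exists $\alpha\in(0,1]$ such that, for every $G$ and every non-empty increasing event $A$,
\begin{equation}
\E\big[\phi^0_{G,\beta_3}[A]^{-\alpha}\big]\leq\P_{G,\beta_2}[A]^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
Regard $F=\phi[A]$ as a function of the variables $K_e=\beta J_e$, which range over a compact interval of $(0,\infty)$. Fix all of them except one. By~\eqref{eq:one_edge}, on the whole interval,
\[
c\chi\leq\frac{\partial\log F}{\partial K_e}\leq C\chi,\qquad\text{where }\chi=\frac{\nabla_eA}{\phi[A|\omega_e=1]}\in[0,1]
\]
does not depend on $K_e$. For a set $T$ of edges, let
\[
\mathsf M^+_TF=\big(\E_T[F^\alpha]\big)^{1/\alpha}\quad\text{and}\quad \mathsf M^-_TF=\big(\E'_T[F^{-\alpha}]\big)^{-1/\alpha}.
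\]
Here $\E_T$ averages over $K_e=\beta_2J_e$, $e\in T$, and $\E'_T$ averages over $K_e=\beta_3J_e$, $e\in T$. By Hoeffding's lemma,
\[
\log\mathsf M^-_eF-\log\mathsf M^+_eF\geq\E'_e[\log F]-\E_e[\log F]-C\alpha\chi^2\geq c\chi-C\alpha\chi^2,
\]
which is non-negative if $\alpha$ is small.

We deduce that $\mathsf M^-_TF\geq\mathsf M^+_TF$ for every $T$, by induction. For $e\notin T$,
\[
\mathsf M^-_e\mathsf M^-_TF\geq\mathsf M^-_e\mathsf M^+_TF\geq\mathsf M^+_T\mathsf M^-_eF\geq\mathsf M^+_T\mathsf M^+_eF,
\]
where the middle step is the concavity of the harmonic mean, applied to $F^\alpha$. To finish, take $T=E$ and use $F^\alpha\geq F$.
\end{proof}

Lemma~\ref{l:quenched} leads to a local uniqueness statement. Let $\two_x(m,n)$ be the event that the configuration restricted to $B(x,n)$ has two distinct clusters that meet both $B(x,m)$ and $\partial B(x,n)$. Set
\[
w_\beta(m,n)=\E\sup_\xi\phi^\xi_{B_n,\beta}[\two_0(m,n)],
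\]
where $\xi$ ranges over all identifications of vertices of $\partial B_n$.

\begin{prop}[Two-arm estimate]\label{p:two}
There exists an integer $L\geq2$ such that
\begin{equation}
\lim_{m\to\infty}\int_{\beta_3}^{\beta_7}w_\beta(m,m^L)\,\d\beta=0.
\end{equation}
\end{prop}

The proof is given in Section~\ref{s:two}.

\section{Sharp thresholds}\label{s:threshold}

We now show that a connection whose probability is at least a small negative power of $r$ becomes very likely once we increase $\beta$ and enlarge the sets by $r$. For $S\subset\Z^d$, let $S^{(r)}$ be the set of points within distance $r$ of $S$.

\begin{prop}\label{p:threshold}
There exist $\kappa>0$ and $r_0$ such that the following holds for all $r\geq r_0$, $N\geq1$, $S,T\subset B_N$ and $\beta\in[\beta_0,\beta_6]$. If $\P_{B_N,\beta}[S\lr T]\geq r^{-\kappa}$, then
\begin{equation}
\P_{B_{N+r},\beta+\varepsilon}\big[S^{(r)}\lr T^{(r)}\big]\geq1-r^{-\kappa}.
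\end{equation}
\end{prop}

\begin{proof}
Let $m=\lfloor\sqrt r/2\rfloor$, so that $3m(m+1)\leq r$ for $r$ large. For $0\leq j\leq m+1$, set
\[
G_j=B_{N+3mj},\qquad S_j=S^{(3mj)},\qquad T_j=T^{(3mj)},\qquad g_j(s)=\P_{G_j,s}[S_j\lr T_j].
\]
The function $g_j(s)$ is non-decreasing in $j$ and in $s$. By telescoping, there is $j\in\{1,\dots,m\}$ such that
\begin{equation}\label{eq:pigeon}
\int_\beta^{\beta+\varepsilon}\big(g_{j+1}(s)-g_{j-1}(s)\big)\,\d s\leq\frac2m.
\end{equation}
Fix this $j$, and let $A=\{S_j\lr T_j\}$ and $\phi=\phi^0_{G_j,s}$. We claim that, for every edge $e$ of $G_j$,
\begin{equation}\label{eq:small_influence}
\E\cov(\mathbf 1_A,\omega_e)\leq g_{j+1}(s)-g_{j-1}(s)+2\bar\Delta_s(m).
\end{equation}
Write $B=B(x_e,m)$. There are three cases.

If $B\not\subset G_j$, then $e$ is not an edge of $G_{j-1}$. Therefore
\[
\cov(\mathbf 1_A,\omega_e)\leq\phi[A]-\phi[A|\omega_e=0]\leq\phi[A]-\phi^0_{G_{j-1},s}[S_{j-1}\lr T_{j-1}],
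\]
and the right side has mean $g_j(s)-g_{j-1}(s)$.

If $B\subset G_j$ and $B$ is disjoint from $S_j\cup T_j$, then Lemma~\ref{l:cov} applies directly.

If $B\subset G_j$ and $B$ meets $S_j\cup T_j$, then $B$ is contained in $S_{j+1}$ or in $T_{j+1}$. Let $A'\supset A$ be the event that $S_{j+1}\cap G_j$ is connected to $T_{j+1}\cap G_j$. Applying Lemma~\ref{l:cov} to $A'$ gives
\[
\cov(\mathbf 1_A,\omega_e)\leq2\Delta_e(m)+\phi[A'\setminus A],
\]
and the last term has mean at most $g_{j+1}(s)-g_j(s)$. This proves~\eqref{eq:small_influence}.

By~\eqref{eq:pigeon} and Lemma~\ref{l:delta}, the right side of~\eqref{eq:small_influence} is at most $m^{-1/2}$ for all $s\in[\beta,\beta+\varepsilon]$ outside a set of measure $Cm^{-1/2}\leq\varepsilon/2$. For these $s$, Proposition~\ref{p:influence} gives $g_j'\geq c\,g_j(1-g_j)\log r$. We may assume $g_j(\beta+\varepsilon)<1$. Then $\log\frac{g_j}{1-g_j}$ increases by at least $2\kappa\log r$ over $[\beta,\beta+\varepsilon]$, where $\kappa=c\varepsilon/4$. Since $g_j(\beta)\geq g_0(\beta)\geq r^{-\kappa}$, we obtain $g_j(\beta+\varepsilon)\geq1-r^{-\kappa}$, which implies the result.
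\end{proof}

\section{Percolation in slabs}\label{s:slab}

We first improve~\eqref{eq:poly}, showing that the cost of crossing a bounded range of large scales does not depend on that range.

\begin{lemma}\label{l:ratio}
For every integer $\lambda\geq2$, if $r$ is large enough, then
\begin{equation}
\P_{B_{3\lambda r},\beta_4}[y\lr B_r]\geq\frac\theta2,\qquad\text{for all }y\in B_{\lambda r}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume $y\notin B_r$. Let $m=\lfloor(r/2)^{1/L}\rfloor$. By~\eqref{eq:poly}, for $r$ large,
\[
\P_{B_{2\lambda r},\beta_2}[y\lr B_{\lfloor r/4\rfloor}]\geq(16\lambda)^{-C}\geq m^{-\kappa}.
\]
Proposition~\ref{p:threshold}, with enlargement $m$, then gives, for all $\beta\geq\beta_3$,
\[
\P_{B_{3\lambda r},\beta}\big[B(y,m)\lr B_{\lfloor r/2\rfloor}\big]\geq1-m^{-\kappa}.
\]
The box $B(y,m^L)$ is disjoint from $B_{\lfloor r/2\rfloor}$. So, if the last event occurs, $y\lr\partial B(y,m^L)$, and $\two_y(m,m^L)$ fails, then $y\lr B_r$. By~\eqref{eq:theta} and monotonicity in $\beta$,
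\[
\P_{B_{3\lambda r},\beta_4}[y\lr B_r]\geq\theta-m^{-\kappa}-\inf_{\beta\in[\beta_3,\beta_4]}w_\beta(m,m^L).
\]
By Proposition~\ref{p:two}, the right side tends to $\theta$ as $r\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:slab}]
We begin by establishing a finite-size criterion. Given an integer $\lambda\geq2$ and a large $r$, let
\[
k=\Big\lceil\frac{L\log(2r)}{\log\lambda}\Big\rceil\quad\text{and}\quad N=\lambda^kr\geq r(2r)^L.
\]
Apply Lemma~\ref{l:chain} in $B_{3N}$ to the sets $Y_i=B_{\lambda^{k-i}r}$, $0\leq i\leq k$. By Lemma~\ref{l:ratio} we may take $p=\theta/2$, and so
\[
\P_{B_{3N},\beta_5}[y\lr B_r]\geq(c\theta/2)^{2k},\qquad\text{for all }y\in B_N.
\]
The constants $c$, $\theta$, $L$ and $\kappa$ do not depend on $\lambda$. We can therefore fix $\lambda$ so that the right side is at least $r^{-\kappa}$ for all large $r$. Proposition~\ref{p:threshold} now yields
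\begin{equation}\label{eq:ball_to_ball}
\P_{B_{4N},\beta_6}[B(y,2r)\lr B_{2r}]\geq1-r^{-\kappa},\qquad\text{for all }y\in B_N.
\end{equation}

Call $z\in\Z^d$ \emph{good} if $\two_{Nz}(2r,(2r)^L)$ fails and, for each of the $2d$ neighbours $z'$ of $z$, the boxes $B(Nz,2r)$ and $B(Nz',2r)$ are connected inside $B(Nz,4N)$. Let $\delta>0$. By~\eqref{eq:ball_to_ball} and Proposition~\ref{p:two}, we can choose $r$ and then $\beta\in[\beta_6,\beta_7]$ such that
\begin{equation}\label{eq:criterion}
\E\sup_\xi\phi^\xi_{B(Nz,4N),\beta}[z\text{ is bad}]\leq\delta.
\end{equation}
If $z_0,\dots,z_l$ is a nearest-neighbour path of good sites, then $B(Nz_0,2r)\lr B(Nz_l,2r)$. Indeed, the two open paths that join $B(Nz_i,2r)$ to the previous box and to the next one both reach $\partial B(Nz_i,(2r)^L)$, so they belong to the same cluster.

Set $H=8N$. For $n<8N$, the bound~\eqref{eq:slab} follows by opening all edges. For $n\geq8N$, consider the planar square grid
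\[
\mathbb G=\{4,\dots,\lfloor n/N\rfloor-4\}^2\times\{4\}^{d-2}.
\]
For $z\in\mathbb G$, the box $B(Nz,4N)$ lies in $S(n,H)$. Any $\ell$ sites of $\mathbb G$ include at least $\ell/81$ whose boxes are pairwise disjoint. Given $J$, the probability that these are all bad is at most the product of the suprema in~\eqref{eq:criterion}, and these suprema are independent. Hence any $\ell$ given sites are all bad with $\P_{S(n,H),\beta}$-probability at most $\delta^{\ell/81}$.

Suppose that $z,z'\in\mathbb G$ are not joined by a path of good sites. By planar duality, some $*$-connected set of bad sites meets every path from $z$ to $z'$ in $\mathbb G$. If this set has $\ell$ sites, it lies within distance $\ell$ of $z$ or $z'$. This is clear if the side of $\mathbb G$ has at most $\ell$ sites. Otherwise, the smallest rectangle containing the set has connected complement in $\mathbb G$, so it must contain $z$ or $z'$. There are at most $C_0^\ell$ such sets, for an absolute constant $C_0$. We fix $\delta$ with $\sum_{\ell\geq1}C_0^\ell\delta^{\ell/81}\leq\frac12$, and obtain
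\[
\P_{S(n,H),\beta}[B(Nz,2r)\lr B(Nz',2r)]\geq\frac12,\qquad\text{for all }z,z'\in\mathbb G.
\]

Finally, given $x,y\in S(n,H)$, take $z,z'\in\mathbb G$ with $Nz$ within distance $5N$ of $x$ and $Nz'$ within distance $5N$ of $y$. All edges of the slab inside $B(x,6N)$ or $B(y,6N)$ are open with probability bounded below in terms of $N$. The FKG inequality then gives~\eqref{eq:slab} at $\beta$, and hence at $\beta_7$. By Lemma~\ref{l:reduction}, the theorem follows.
\end{proof}

\section{Two-arm estimates}\label{s:two}

It remains to prove Proposition~\ref{p:two}. Following~\cite{cerf}, we first bound the two-arm probability at an edge and then bring two arms issued from a box next to each other. The second step is done for fixed couplings.

\begin{proof}[Proof of Proposition~\ref{p:two}]
Consider the configuration in $B=B(x_e,r)$ with the edge $e$ removed. Let $D^0_e$ be the event that the endpoints of $e$ are connected to each other. Let $D^1_e\supset D^0_e$ be the event that they are connected to each other or are both connected to $\partial B$. With $p_e=1-e^{-2\beta J_e}$, we have
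\[
\phi^i_{B,\beta}[\omega_e=1]=t_e+(p_e-t_e)\,\phi^i_{B,\beta}[D^i_e],\qquad i=0,1,
\]
and $p_e-t_e\geq c$. Both events are increasing. So any measure $\phi$ whose restriction to $B$ lies between $\phi^0_{B,\beta}$ and $\phi^1_{B,\beta}$ satisfies
\begin{equation}\label{eq:edge_two}
\phi[D^1_e\setminus D^0_e]\leq\phi^1_{B,\beta}[D^1_e]-\phi^0_{B,\beta}[D^0_e]\leq C\Delta_e(r).
\end{equation}

Now let $n\geq10m$, $r=\lfloor n/2\rfloor$, $\Lambda=B_{5m}$ and $\phi=\phi^\xi_{B_n,\beta}$, with $\beta\geq\beta_3$. For $x,y\in B_m$, let $\tau_{xy}=\phi^0_{\Lambda,\beta_3}[x\lr y]$. Let $T_{xy}$ be the event that $x$ and $y$ lie in distinct clusters, both reaching $\partial B_n$. We claim that
\begin{equation}\label{eq:cerf}
\tau_{xy}\,\phi[T_{xy}]\leq C\sum_{e\subset\Lambda}\Delta_e(r).
\end{equation}
Condition on the vertex set $W$ of the cluster of $x$ and on all edges touching it, and suppose that $W$ meets $\partial B_n$ and $y\notin W$. The conditional law $\phi'$ of the remaining edges satisfies the FKG inequality and dominates $\phi^0_{\Lambda\setminus W,\beta}$ on $\Lambda\setminus W$. By the first part of Lemma~\ref{l:trails}, applied in $\Lambda$ to the set $W\cap\Lambda$, we have $\tau_{xy}\leq\sum_{uv}\phi'[y\lr u]$. The sum is over the edges of $\Lambda$ with $u\notin W$ and $v\in W$. By the FKG inequality,
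\[
\tau_{xy}\,\phi'[y\lr\partial B_n]\leq\sum_{uv}\phi'[y\lr u,\ y\lr\partial B_n].
\]
On each event on the right, the endpoints of $e=uv$ lie in distinct clusters reaching $\partial B_n$, so $D^1_e\setminus D^0_e$ occurs. Averaging over the conditioning and using~\eqref{eq:edge_two} proves~\eqref{eq:cerf}.

We next bound the lower tail of $\tau_{xy}$. Apply~\eqref{eq:poly} around $x$, with outer radius $2m$ and inner radius $1$, and then open the edges of $B(x,1)$. This gives $\P_{\Lambda,\beta_2}[x\lr y]\geq m^{-C_1}$ for all $m\geq2$ and some constant $C_1$. By Lemma~\ref{l:quenched} and Markov's inequality,
\[
\P[\tau_{xy}\leq m^{-a}]\leq m^{C_1-\alpha a},\qquad\text{for all }a>0.
\]
Fix $a$ such that $\alpha a-C_1\geq2d+1$. The event $\two_0(m,n)$ is the union of the events $T_{xy}$ over $x,y\in B_m$, and the right side of~\eqref{eq:cerf} does not depend on $\xi$. Therefore
\[
w_\beta(m,n)\leq Cm^{2d}\Big(m^{-2d-1}+m^{a+d}\,\bar\Delta_\beta(\lfloor n/2\rfloor)\Big).
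\]
Take $n=m^L$ with $L>a+3d$, integrate in $\beta$, and apply Lemma~\ref{l:delta}.
\end{proof}

\section{Coarse graining of the supercritical phase}\label{s:coarse}

We return to a general law $\nu$. For couplings in $[0,1]$ and $d\geq3$, Theorem~2.1 of~\cite{w1} gives the conclusion of Theorem~\ref{t:coarse} under the following hypothesis. Let $\Lambda_{N,K}$ be the graph formed by the edges with at least one endpoint in the box $\{1,\dots,N-1\}^{d-1}\times\{1,\dots,K-1\}$. The hypothesis is that, for some $K$,
\begin{equation}\label{eq:SP}
\inf_N\ \inf_{x,y\in\Lambda_{N,K}}\P_{\Lambda_{N,K},\beta}[x\lr y]>0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:coarse}]
After rescaling $\beta$, we may assume that the couplings lie in $[0,1]$. Take $H$ from Theorem~\ref{t:slab} and $K=H+2$. Each edge is open with averaged probability at least $\E\tanh(\beta J_e)>0$. By the FKG inequality, it is thus enough to check~\eqref{eq:SP} for $N\geq K$ and for $x,y$ in the box above.

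Go from $x$ to $y$ by changing one coordinate at a time. Since $d-1\geq2$, any two consecutive points lie in a common copy of $S(N-2,H)$ inside the box, obtained by a translation and a permutation of the coordinates. By Theorem~\ref{t:slab} and monotonicity in the domain, they are connected with probability at least $c$. The FKG inequality gives $\P_{\Lambda_{N,K},\beta}[x\lr y]\geq c^d$, which proves~\eqref{eq:SP}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{aiz} M.~Aizenman. Geometric analysis of $\varphi^4$ fields and Ising models. \emph{Comm. Math. Phys.} 86, 1982.

\bibitem{accn} M.~Aizenman, J.~T. Chayes, L.~Chayes, and C.~M. Newman. The phase boundary in dilute and random Ising and Potts ferromagnets. \emph{J. Phys. A} 20, L313--L318, 1987.

\bibitem{af} M.~Aizenman and R.~Fern\'andez. On the critical behavior of the magnetization in high-dimensional Ising models. \emph{J. Stat. Phys.} 44, 1986.

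\bibitem{ab} C.~Alves and R.~Baldasso. Sharp threshold for two-dimensional majority dynamics percolation. arXiv:1912.06524.

\bibitem{bod} T.~Bodineau. Slab percolation for the Ising model. \emph{Probab. Theory Related Fields} 132, 2005.

\bibitem{bgw} T.~Bodineau, B.~Graham, and M.~Wouts. Metastability in the dilute Ising model. \emph{Probab. Theory Related Fields} 157, 2013.

\bibitem{borell} C.~Borell. Positivity improving operators and hypercontractivity. \emph{Math. Z.} 180, 1982.

\bibitem{bkkkl} J.~Bourgain, J.~Kahn, G.~Kalai, Y.~Katznelson, and N.~Linial. The influence of variables in product spaces. \emph{Israel J. Math.} 77, 1992.

\bibitem{cerf} R.~Cerf. A lower bound on the two-arms exponent for critical percolation on the lattice. \emph{Ann. Probab.} 43, 2015.

\bibitem{cmt} D.~Contreras, S.~Martineau, and V.~Tassion. Supercritical percolation on graphs of polynomial growth. \emph{Duke Math. J.} 173, 2024.

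\bibitem{dkt} H.~Duminil-Copin, G.~Kozma, and V.~Tassion. Upper bounds on the percolation correlation length. In \emph{In and Out of Equilibrium 3}, Birkh\"auser, 2021.

\bibitem{dct} H.~Duminil-Copin and V.~Tassion. A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model. \emph{Comm. Math. Phys.} 343, 2016.

\bibitem{eh} P.~Easo and T.~Hutchcroft. The critical percolation probability is local. arXiv:2310.10983.

\bibitem{ghm} H.-O. Georgii, O.~H\"aggstr\"om, and C.~Maes. The random geometry of equilibrium phases. In \emph{Phase Transitions and Critical Phenomena} 18, Academic Press, 2001.

\bibitem{gg} B.~Graham and G.~Grimmett. Influence and sharp-threshold theorems for monotonic measures. \emph{Ann. Probab.} 34, 2006.

\bibitem{grim} G.~Grimmett. \emph{The Random-Cluster Model}. Springer, 2006.

\bibitem{pog} G.~Grimmett. \emph{Probability on Graphs}. Cambridge University Press, 2010.

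\bibitem{gm} G.~Grimmett and J.~Marstrand. The supercritical phase of percolation is well behaved. \emph{Proc. Roy. Soc. London Ser. A} 430, 1990.

\bibitem{gkpps} T.~S. Gunaratnam, D.~Krachun, C.~Panagiotis, R.~Panis, and F.~Severo. Supercritical sharpness for the random cluster representation of real-valued spin models. arXiv:2608.18045.

\bibitem{gpps} T.~S. Gunaratnam, C.~Panagiotis, R.~Panis, and F.~Severo. Supercritical sharpness for Ising double random currents. arXiv:2610.20583.

\bibitem{kn} G.~Kozma and S.~Nitzan. A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality. arXiv:2401.12397.

\bibitem{lp} J.~L. Lebowitz and C.-E. Pfister. Surface tension and phase coexistence. \emph{Phys. Rev. Lett.} 46, 1981.

\bibitem{lieb} E.~H. Lieb. A refinement of Simon's correlation inequality. \emph{Comm. Math. Phys.} 77, 1980.

\bibitem{pis} \'A.~Pisztora. Surface order large deviations for Ising, Potts and percolation models. \emph{Probab. Theory Related Fields} 104, 1996.

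\bibitem{sev} F.~Severo. Slab percolation for the Ising model revisited. \emph{Electron. Commun. Probab.} 29, 2024.

\bibitem{simon} B.~Simon. Correlation inequalities and the decay of correlations in ferromagnets. \emph{Comm. Math. Phys.} 77, 1980.

\bibitem{tal} M.~Talagrand. On Russo's approximate zero-one law. \emph{Ann. Probab.} 22, 1994.

\bibitem{w1} M.~Wouts. A coarse graining for the Fortuin--Kasteleyn measure in random media. \emph{Stochastic Process. Appl.} 118, 2008. arXiv:0705.1630.

\bibitem{w2} M.~Wouts. Surface tension in the dilute Ising model. The Wulff construction. \emph{Comm. Math. Phys.} 289, 2009.

\bibitem{w3} M.~Wouts. Slow dynamics for the dilute Ising model in the phase coexistence region. \emph{J. Stat. Phys.} 148, 2012.

\end{thebibliography}

\end{document}
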